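\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amscd}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
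\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Short resolutions of the diagonal and varieties of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth complex projective variety whose diagonal dimension equals its dimension is of Fano type. It follows that an $n$-dimensional variety with a full exceptional collection of $n+1$ arbitrary complexes is a Fano variety, and that a full exceptional collection with $n+1$ blocks forces rational connectedness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A full exceptional collection is expected to exist only on a variety with many rational curves. This is hard to prove because the members of the collection are arbitrary complexes, so that morphisms between them carry no evident positivity. In this paper we obtain such positivity whenever the diagonal has a resolution of the least possible length. In particular, we show in every dimension that a variety with a full exceptional collection of the least possible length is Fano.

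\subsection{An overview of short exceptional collections}

Throughout, $X$ is a smooth connected complex projective variety of dimension $n\ge 1$, and $\D(X)$ is its bounded derived category of coherent sheaves. Objects $E_1,\dots,E_m$ form a {\sf full exceptional collection} if they generate $\D(X)$ and satisfy
$$
\Ext^\bullet(E_i,E_i)=\CC,\qquad \Ext^\bullet(E_j,E_i)=0\quad\text{for } i<j.
$$
A {\sf block} is a set of consecutive members with no $\Ext$'s between distinct members in either direction.

The length $m$ is the rank of $K_0(X)$, so it is at least $n+1$. Following~\cite{GKMS}, we call $X$ a {\sf minifold} if it has a full exceptional collection of length $n+1$. The basic example is $\PP^n$, by Beilinson's theorem~\cite{Bei}. Other examples are the odd-dimensional quadrics and the threefolds $V_5$ and $V_{22}$. All of these are Fano varieties.

\begin{problem}\label{problem}
Is every minifold a Fano variety?
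\end{problem}

A minifold has Picard number one, so it is Fano if and only if it is rationally connected. Thus Problem~\ref{problem} is the minimal length case of the following conjecture. Lin, Zhang and Zhang proposed it after disproving Orlov's conjecture that a variety with a full exceptional collection is rational.

\begin{conjecture}[{\cite[Conj.~1.10]{LZZ}}]\label{conj-rc}
If $\D(X)$ has a full exceptional collection, then $X$ is rationally connected.
\end{conjecture}

The known results restrict either the dimension or the objects.

\begin{description}
\item[Sheaves] Bondal and Polishchuk~\cite{BP} proved that $X$ is Fano if it has a full exceptional collection of $n+1$ coherent sheaves.
\item[Minifolds of small dimension] Galkin, Katzarkov, Mellit and Shinder classified minifolds of dimension at most $3$, and showed that the only \emph{Fano} minifold of dimension $4$ is $\PP^4$, see~\cite[Thm.~1.1]{GKMS}.
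\item[Surfaces] Lin and Zhang proved that a surface with a full exceptional collection is rational if the collection consists of line bundles~\cite{LZ1}, or has at most three blocks~\cite[Thm.~9.1]{LZ2}.
\item[Threefolds] Conjecture~\ref{conj-rc} holds for Picard number at most two~\cite{LZZ}.
\item[Tilting objects] Tomonaga~\cite{Tom} proved that $X$ is weak Fano if it has a tilting bundle whose endomorphism algebra has global dimension $n$. This was extended to cyclic strong collections of complexes in~\cite[Thm.~B.1]{LZZ}.
\end{description}

\subsection{The statement of results}

Our first result solves Problem~\ref{problem}.

\begin{theorem}\label{th-minifold}
If $\D(X)$ has a full exceptional collection of length $n+1$, then $X$ is a Fano variety of Picard number one.
\end{theorem}

\begin{corollary}\label{cor-minifold}
$(i)$ The only minifold of dimension $4$ is $\PP^4$.

\noindent
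$(ii)$ In each dimension there are finitely many deformation types of minifolds.

\noindent
$(iii)$ A variety with ample canonical class and with the Betti numbers of $\PP^n$ has no full exceptional collection.
\end{corollary}

We deduce Theorem~\ref{th-minifold} from a statement in which no exceptional objects appear. The {\sf diagonal dimension} $\Ddim X$, studied in~\cite{BF,EL}, is the least $d$ such that $\CO_\Delta\in\D(X\times X)$ is a direct summand of an iterated extension of $d+1$ objects of the form $F\boxtimes G$. One always has $\Ddim X\ge n$. Equality holds for toric varieties~\cite{HHL}, and Olander~\cite{Ol} proved that among curves it holds only for $\PP^1$.

We say that $X$ is {\sf of Fano type} if there is an effective $\QQ$-divisor $D$ such that $(X,D)$ is klt and $-(K_X+D)$ is ample. The main result of the paper extends Olander's theorem to all dimensions.

\begin{theorem}\label{th-main}
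If $\Ddim X=n$, then $X$ is of Fano type. In particular, $X$ is rationally connected and is a Mori dream space.
\end{theorem}

\begin{corollary}\label{cor-blocks}
Assume that $\D(X)$ has either
\begin{enumerate}
\item a full exceptional collection with at most $n+1$ blocks, or
\item a tilting complex whose endomorphism algebra has global dimension at most $n$.
\end{enumerate}
Then $X$ is of Fano type, and hence rationally connected.
\end{corollary}

For $n=2$, part (1) recovers the three-block theorem of~\cite{LZ2}. All these results are proved in Section~\ref{ss-proofs}.

\begin{remark}\label{rem-sharp}
Toric varieties show that in Theorem~\ref{th-main} one cannot replace ``of Fano type'' by ``weak Fano''. Neither can one replace the diagonal dimension by the Rouquier dimension. Indeed, the blowup of $\PP^2$ at nine general points has Rouquier dimension $2$ by~\cite{Pir}, and its anticanonical class is not big.
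\end{remark}

\subsection{An overview of the proof}

Consider first $\PP^1$ with homogeneous coordinates $u,v$. The diagonal is cut out by $u\boxtimes v-v\boxtimes u$. Differentiating this equation along the second factor gives the Wronskian $u\,dv-v\,du$, which identifies $\CO(2)$ with the anticanonical bundle.

We show that every resolution of the diagonal of length $n$ produces a matrix version of the Wronskian. Namely, there are a reflexive sheaf $\CE$ on $X$, endomorphisms $a_{\nu,i}$ of $\CE$, and homomorphisms $b_\nu\colon\CE\to\CE\otimes\omega_X^{-1}$, such that
$$
\sum_\nu \tr\bigl(b_\nu\cdot\partial_1a_{\nu,1}\cdots\partial_na_{\nu,n}\bigr)=\pm\,\partial_1\wedge\dots\wedge\partial_n
\eqno{(\star)}
$$
for all rational vector fields $\partial_1,\dots,\partial_n$. To differentiate an endomorphism one has to write it as a matrix in a rational frame of $\CE$. The essential point is that $(\star)$ holds in \emph{every} frame compatible with a certain direct sum decomposition of $\CE$.

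Traces of products of homomorphisms $\CE\to\CE\otimes\omega_X^{-1}$ are pluri-anticanonical sections. We study them by making two choices of frame.
\begin{itemize}
\item If these sections vanish to too high an order along a divisor over $X$, then in a suitable frame the left side of $(\star)$ vanishes to a higher order than the right side. This gives the klt condition.
\item If their ratios are constant along a vector field, then in a suitable frame the left side of $(\star)$ is zero. This shows that $-K_X$ is big.
\end{itemize}

The proof of $(\star)$ refines the ghost map argument by which Rouquier~\cite{Rou} bounded the dimension of $\D(X)$ from below. That argument shows that a certain morphism is nonzero, and we compute this morphism. Chains of morphisms which close up after a twist by $\omega_X^{-1}$ also underlie Kuznetsov's height of an exceptional collection~\cite{Kuz}, which is the tool used in~\cite{LZ1,LZ2}. The frames are supplied by classical facts about traces of matrices~\cite{Bass,Pro}.

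\subsection{Further questions}

We do not prove Conjecture~\ref{conj-rc} for collections with more than $n+1$ blocks. The conclusion of Corollary~\ref{cor-blocks} can fail for them, as the surface in Remark~\ref{rem-sharp} shows. We also leave open the converse of the main theorem.

\begin{question}
Does every smooth complex projective variety of Fano type satisfy $\Ddim X=\dim X$?
\end{question}

\begin{question}
Does a full exceptional collection with $n+1$ blocks force $-K_X$ to be nef?
\end{question}

\subsection{The structure of the paper}

Section~\ref{s-prelim} contains the notation and the facts we need about the diagonal dimension, duality and discrepancies.

In Section~\ref{s-trace} we prove the identity $(\star)$.

In Section~\ref{s-sections} we apply it to pluri-anticanonical sections.

In Section~\ref{s-collections} we pass to exceptional collections and prove the results stated above.

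The Appendix (Section~\ref{s-appendix}) contains two lemmas on matrices used in Section~\ref{s-sections}.

\section{Preliminaries}\label{s-prelim}

\subsection{Notation}

All functors between derived categories are derived. We write
\begin{itemize}
\item $\omega$ for the canonical bundle of $X$, and $\CO_\Delta$ for the structure sheaf of the diagonal in $X\times X$;
\item $\eta$ for the generic point of $X$, and $\KK=\CC(X)$;
\item $F^\vee$ for the dual of $F\in\D(X)$, and $\CH^\bullet(F)=\bigoplus_j\CH^j(F)$;
\item $F_\eta$ for the stalk of $\CH^\bullet(F)$ at $\eta$, a graded vector space over $\KK$.
\end{itemize}
The derived category of a field is equivalent to the category of graded vector spaces. So the restriction of $F$ to $\Spec\KK$ is identified, functorially in $F$, with the complex $F_\eta$ with zero differential.

Let $\LL$ be an algebraic extension of $\KK$. The space $\Der(\LL)$ of $\CC$-linear derivations of $\LL$ equals $T_{X,\eta}\otimes_\KK\LL$, and therefore
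$$
\textstyle\bigwedge^n\Der(\LL)=\omega^{-1}_\eta\otimes_\KK\LL.
$$
Derivations are applied to matrices entry by entry.

\subsection{Towers}

An object $F\boxtimes G$ with $F,G\in\D(X)$ is called a {\sf box product}. A shift of a box product is again a box product.

\begin{definition}\label{def-tower}
A {\sf tower of length $d$} is a sequence of distinguished triangles
\begin{equation}\label{tower}
C_i\to N_i\to N_{i+1}\to C_i[1],\qquad 0\le i\le d,
\end{equation}
in $\D(X\times X)$ such that $N_{d+1}=0$ and every $C_i$ is a box product. The number $\Ddim X$ is the least length of a tower for which $\CO_\Delta$ is a direct summand of $N_0$.
\end{definition}

A tower can be lengthened by appending zero objects. The next lemma shows that our definition agrees with the usual one, in which sums and summands are allowed at each step.

\begin{lemma}\label{lem-summands}
Assume that we are given triangles~\eqref{tower} with $N_{d+1}=0$, and that each $C_i$ is a direct summand of a finite direct sum of box products. Then $N_0$ is a direct summand of the initial object $N'_0$ of a tower of length $d$.
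\end{lemma}

\begin{proof}
The object $\bigoplus_j F_j\boxtimes G_j$ is a summand of $(\bigoplus_j F_j)\boxtimes(\bigoplus_j G_j)$. Hence $C_0\oplus C$ is a box product for some $C$, which settles the case $d=0$. If $d>0$, then by induction $N_1\oplus N$ is the initial object of a tower of length $d-1$ for some $N$. Adding split triangles to the first triangle, we obtain
$$
C_0\oplus C\to N_0\oplus C\oplus N\to N_1\oplus N\to (C_0\oplus C)[1],
$$
and this extends that tower by one step.
\end{proof}

\subsection{Duality}

Let $\iota\colon Z\to Y$ be a regular closed embedding of codimension $n$. For a perfect complex $C$ on $Y$ there is an isomorphism
$$
\iota^!C\cong\iota^*C\otimes\det N_{Z/Y}[-n],
$$
which is functorial in $C$ and compatible with flat base change~\cite[Ch.~III]{Har}. For the diagonal it gives
\begin{equation}\label{dual-diag}
\Hom(\CO_\Delta,F\boxtimes G)=\Hom(F^\vee,G\otimes\omega^{-1}[-n]).
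\end{equation}
For a rational point $x$ of a smooth $n$-dimensional variety over a field it gives
\begin{equation}\label{dual-point}
\Hom(\CO_x,C)=H^{-n}(x^*C)\otimes\textstyle\bigwedge^nT_x.
\end{equation}
The Koszul resolution identifies the algebra $\Ext^\bullet(\CO_x,\CO_x)$ with $\bigwedge^\bullet T_x$. In degree $n$ this identification agrees up to sign with~\eqref{dual-point} for $C=\CO_x[n]$. By adjunction, a morphism $\varphi\colon C\to\CO_x[n]$ is a linear form on $H^{-n}(x^*C)$. So the functoriality of~\eqref{dual-point} shows that for every $\tau\colon\CO_x\to C$
\begin{equation}\label{composition}
\varphi\circ\tau=\pm\,\varphi(\tau)\qquad\text{in }\ \Ext^n(\CO_x,\CO_x)=\textstyle\bigwedge^nT_x,
\end{equation}
where on the right the linear form is applied to the first factor of~\eqref{dual-point}.\subsection{Discrepancies}

A {\sf divisor over $X$} is a prime divisor $E$ on a smooth variety $Y$ with a proper birational morphism $\mu\colon Y\to X$. Let $v_E$ be the corresponding valuation of $\KK$, and let $k_E$ be the multiplicity of $E$ in the Jacobian divisor $K_{Y/X}$. For $s\in H^0(X,\omega^{-j})$ let $\ord_E(s)$ be the multiplicity of $E$ in $\mu^*\mathrm{div}(s)$. We put $\ord_E(0)=\infty$.

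A generator $\theta$ of $\omega_Y^{-1}$ at the generic point of $E$ is, up to a unit, the product of the Jacobian of $\mu$ and a local generator of $\omega^{-1}$. Hence
\begin{equation}\label{valuation}
v_E(s/\theta^j)=\ord_E(s)-jk_E.
\end{equation}

\begin{lemma}\label{lem-fano}
Assume that $-K_X$ is big. Assume also that there is $m\ge1$ such that for every divisor $E$ over $X$ some $s\in H^0(X,\omega^{-m})$ satisfies $\ord_E(s)<m(k_E+1)$. Then $X$ is of Fano type.
\end{lemma}

\begin{proof}
Squaring the sections, we may assume that $m\ge2$. Let $\mu\colon Y\to X$ be a log resolution of the linear system $|-mK_X|$, and let $Z$ be the fixed part of its pullback. Let $mD$ be a general member of the system. By Bertini's theorem $\mu^*(mD)=M+Z$, where $M$ is smooth, has no component in common with $Z+K_{Y/X}$, and $M+Z+K_{Y/X}$ has simple normal crossing support. We have
$$
\mu^*(K_X+D)=K_Y+\tfrac1mM+\tfrac1mZ-K_{Y/X}.
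$$
By assumption, all coefficients of $\frac1mM+\frac1mZ-K_{Y/X}$ are less than $1$. So $(X,D)$ is klt.

Since $-K_X$ is big, we can write $-K_X\sim_\QQ H+D'$ with $H$ ample and $D'$ effective. Put $D_t=(1-t)D+tD'$. For a small rational $t>0$ the pair $(X,D_t)$ is klt, and $-(K_X+D_t)\sim_\QQ tH$ is ample.
\end{proof}

\section{The trace identity}\label{s-trace}

Let $\CE=\bigoplus_\lambda\CE_\lambda$ be a coherent sheaf with a direct sum decomposition, and let $\LL$ be an algebraic extension of $\KK$. A {\sf frame of $\CE$ over $\LL$} is a basis of $\CE_\eta\otimes_\KK\LL$ which is a union of bases of the spaces $(\CE_\lambda)_\eta\otimes_\KK\LL$. In a frame, an endomorphism of $\CE$ is a matrix with entries in $\LL$, and a homomorphism $\CE\to\CE\otimes\omega^{-1}$ is a matrix with entries in $\bigwedge^n\Der(\LL)$.

This section is devoted to the proof of the following statement.

\begin{proposition}\label{prop-trace}
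Assume that $\Ddim X\le n$. Then there are a reflexive coherent sheaf $\CE=\bigoplus_\lambda\CE_\lambda$ and finitely many homomorphisms
$$
a_{\nu,1},\dots,a_{\nu,n}\in\End(\CE),\qquad b_\nu\in\Hom(\CE,\CE\otimes\omega^{-1})
$$
with the following property. For every algebraic extension $\LL$ of $\KK$, every frame of $\CE$ over $\LL$, and every basis $\partial_1,\dots,\partial_n$ of $\Der(\LL)$ one has
\begin{equation}\label{trace}
\sum_\nu \tr\bigl(b_\nu\cdot\partial_1a_{\nu,1}\cdots\partial_na_{\nu,n}\bigr)=\pm\,\partial_1\wedge\dots\wedge\partial_n.
\end{equation}
\end{proposition}

\subsection{The sheaf $\CE$}\label{ss-sheaf}

Fix a tower~\eqref{tower} of length $n$ with $C_i=F_i\boxtimes G_i$, and morphisms
$$
\sigma\colon\CO_\Delta\to N_0,\qquad \rho\colon N_0\to\CO_\Delta,\qquad \rho\circ\sigma=\mathrm{id}.
$$
Since $N_{n+1}=0$, we can identify $C_n$ with $N_n$. Consider the compositions
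\begin{align*}
e&\colon C_0\to N_0\xrightarrow{\ \rho\ }\CO_\Delta,\\
d_i&\colon C_i\to N_i\to C_{i-1}[1],\qquad 1\le i\le n,\\
\tau&\colon\CO_\Delta\xrightarrow{\ \sigma\ }N_0\to N_1\to\dots\to N_n=C_n.
\end{align*}
By adjunction $e$ is a morphism $G_0\to F_0^\vee$, and by~\eqref{dual-diag} $\tau$ is a morphism $F_n^\vee\to G_n\otimes\omega^{-1}[-n]$. By the K\"unneth formula
$$
d_i=\sum_{\alpha\in I_i}f_\alpha\boxtimes g_\alpha,\qquad
f_\alpha\colon F_i\to F_{i-1}[p_\alpha],\quad g_\alpha\colon G_i\to G_{i-1}[1-p_\alpha],
$$
for some disjoint finite sets $I_i$ and integers $p_\alpha$.

Let $\CG_i$ be the double dual of the sheaf $\CH^\bullet(G_i)$, and let $\CF_i$ be the double dual of $\CH^\bullet(F_i^\vee)$. These are graded reflexive sheaves, with generic fibres $(G_i)_\eta$ and $(F_i)_\eta^\vee$ respectively. The above morphisms induce homomorphisms of sheaves
\begin{equation}\label{cycle}
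\CG_n\xrightarrow{g_\alpha}\cdots\xrightarrow{g_\alpha}\CG_0\xrightarrow{\ e\ }
\CF_0\xrightarrow{f_\alpha^t}\cdots\xrightarrow{f_\alpha^t}\CF_n\xrightarrow{\ \tau\ }\CG_n\otimes\omega^{-1}.
\end{equation}
From now on $f_\alpha\colon(F_i)_\eta\to(F_{i-1})_\eta$ denotes the transpose of $f_\alpha^t$.

The conventions for duals, shifts and tensor products of complexes introduce signs, which depend only on cohomological degrees. We absorb them into the graded components of $e$, $f_\alpha^t$ and $\tau$ in~\eqref{cycle}. After this the following holds with the conventions of ungraded linear algebra. The restriction of $d_i$ to $\Spec\KK\times\Spec\KK$ is $\sum_{\alpha\in I_i}f_\alpha\otimes g_\alpha$. The homomorphism $e$ is given at $\eta$ by the linear form on $(F_0)_\eta\otimes(G_0)_\eta$ defined by the morphism $e$. The homomorphism $\tau$ is given at $\eta$ by the element of $(F_n)_\eta\otimes(G_n)_\eta\otimes\omega_\eta^{-1}$ defined by the morphism $\tau$.

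We put
$$
\CE=\bigoplus_{i=0}^n(\CG_i\oplus\CF_i),
$$
and take for the $\CE_\lambda$ all graded components of all $\CG_i$ and $\CF_i$. The homomorphisms~\eqref{cycle} are extended by zero to $\CE$. For $\nu=(\alpha_1,\dots,\alpha_n)\in I_1\times\dots\times I_n$ we set
\begin{equation}\label{ab}
a_{\nu,i}=g_{\alpha_i},\qquad b_\nu=\tau f^t_{\alpha_n}\cdots f^t_{\alpha_1}e.
\end{equation}

\subsection{Restriction to tangent vectors}

Fix an extension $\LL$ and a frame of $\CE$ over $\LL$. The frame gives homogeneous bases of the spaces $(G_i)_\eta\otimes\LL$ and, by duality, of the spaces $(F_i)_\eta\otimes\LL$. We regard $f_\alpha$ and $g_\alpha$ as matrices in these bases.

Pull back the tower along the flat morphism
$$
X_\LL=\Spec\LL\times X\to X\times X,
$$
keeping the notation for all objects and morphisms. The sheaf $\CO_\Delta$ becomes the structure sheaf $\CO_x$ of an $\LL$-point $x\in X_\LL$, and $T_x=\Der(\LL)$. The complex $x^*C_i=(F_i)_\eta\otimes(G_i)_\eta\otimes\LL$ has zero differential and a distinguished basis. Thus a morphism $C_i\to\CO_x[j]$ is a row vector with entries in $\LL$, supported on the basis elements of degree $-j$.

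A derivation $\partial\in\Der(\LL)$ defines a ring homomorphism
$$
\delta\colon\LL\to\LL[\eps],\qquad \delta(h)=h+\eps\,\partial h,\qquad \eps^2=0.
$$
Let $z\colon\Spec\LL[\eps]\to X_\LL$ be the morphism whose first component is given by the inclusion $\LL\subset\LL[\eps]$, and whose second component is given by $\delta|_\KK$. This is the tangent vector $\partial$ at $x$. The sheaf $J_\partial=z_*\LL[\eps]$ fits into an exact sequence
\begin{equation}\label{jet}
0\to\CO_x\xrightarrow{\ \eps\ }J_\partial\to\CO_x\to0,
\end{equation}
whose class in $\Ext^1(\CO_x,\CO_x)=T_x$ is $\pm\partial$. We put
$$
D_i=\sum_{\alpha\in I_i}f_\alpha\otimes g_\alpha,\qquad
D_i^{\partial}=\sum_{\alpha\in I_i}f_\alpha\otimes\partial g_\alpha.
$$

\begin{lemma}\label{lem-jet}
The frame identifies $\Hom(C_i,J_\partial[j])$ with $\Hom(C_i,\CO_x[j])\otimes_\LL\LL[\eps]$. Under this identification the two maps in~\eqref{jet} induce multiplication by $\eps$ and reduction modulo $\eps$. Composition with $d_i$ is right multiplication by the matrix $D_i+\eps D_i^\partial$.
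\end{lemma}

\begin{proof}
By adjunction, $\Hom(C_i,J_\partial[j])=\Hom(z^*C_i,\LL[\eps][j])$. Both components of the morphism $\Spec\LL[\eps]\to X\times X$ factor through $\Spec\LL$. Therefore
$$
z^*C_i=\bigl((F_i)_\eta\otimes_\KK\LL[\eps]\bigr)\otimes_{\LL[\eps]}
\bigl(((G_i)_\eta\otimes_\KK\LL)\otimes_{\LL,\delta}\LL[\eps]\bigr).
$$
This is a complex of free $\LL[\eps]$-modules with zero differential. The frame gives a basis of it which reduces to the distinguished basis of $x^*C_i$. This proves the first two assertions. In this basis $z^*d_i$ has matrix $\sum_\alpha f_\alpha\otimes\delta(g_\alpha)=D_i+\eps D_i^\partial$.
\end{proof}

\subsection{Proof of the identity}

Now fix a basis $\partial_1,\dots,\partial_n$ of $\Der(\LL)$. Let $t_i\colon\CO_x\to\CO_x[1]$ be the class of~\eqref{jet} for $\partial=\partial_i$. We omit shifts of morphisms from the notation.

\begin{lemma}\label{lem-ghost}
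For each $0\le i\le n$ there is a morphism $u_i\colon N_i\to\CO_x[i]$ such that
\begin{enumerate}
\item the composition $N_0\to N_i\xrightarrow{u_i}\CO_x[i]$ equals $\pm\,t_i\cdots t_1\rho$;
\item the composition $\varphi_i\colon C_i\to N_i\xrightarrow{u_i}\CO_x[i]$ is the row vector
$$
\varphi_i=\pm\,e\,D_1^{\partial_1}\cdots D_i^{\partial_i}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We take $u_0=\rho$. Assume that $u_i$ has been constructed for some $i<n$, and put $J=J_{\partial_{i+1}}$. Let $\tilde\varphi_i\colon C_i\to J[i]$ be the morphism with the same entries as $\varphi_i$, regarded as elements of $\LL\subset\LL[\eps]$. By Lemma~\ref{lem-jet} the left square of the diagram
$$
\begin{CD}
C_i @>>> N_i @>>> N_{i+1} @>>> C_i[1]\\
@V{\tilde\varphi_i}VV @V{u_i}VV @V{u_{i+1}}VV @V{\tilde\varphi_i}VV\\
J[i] @>>> \CO_x[i] @>{\pm t_{i+1}}>> \CO_x[i+1] @>{\pm\eps}>> J[i+1]
\end{CD}
$$
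commutes. The rows are distinguished triangles, so there is a morphism $u_{i+1}$ making the other two squares commute. The middle square gives property (1) for $u_{i+1}$.

Compose the right square with the morphism $C_{i+1}\to N_{i+1}$. We obtain $\eps\circ\varphi_{i+1}=\pm\,\tilde\varphi_i\circ d_{i+1}$. By Lemma~\ref{lem-jet} this is the equality of row vectors
$$
\eps\,\varphi_{i+1}=\pm\,\varphi_i\bigl(D_{i+1}+\eps D_{i+1}^{\partial_{i+1}}\bigr).
$$
Comparing the coefficients of $\eps$ gives property (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-trace}]
Since $C_n=N_n$, we have $u_n=\varphi_n$. Composing the equality in Lemma~\ref{lem-ghost}(1) with $\sigma$, we get
$$
\varphi_n\circ\tau=\pm\,t_n\cdots t_1=\pm\,\partial_1\wedge\dots\wedge\partial_n.
$$
By~\eqref{composition} and Lemma~\ref{lem-ghost}(2), the left side equals, up to sign,
$$
\sum_{(\alpha_1,\dots,\alpha_n)}
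e\Bigl(\bigl(f_{\alpha_1}\cdots f_{\alpha_n}\otimes\partial_1g_{\alpha_1}\cdots\partial_ng_{\alpha_n}\bigr)\tau\Bigr).
$$
Here $e$ is regarded as a linear form and $\tau$ as a tensor. For any matrices $f$ and $g$ of the appropriate sizes we have
$$
e\bigl((f\otimes g)\tau\bigr)=\tr(\tau f^t e\,g),
$$
where on the right $e$ and $\tau$ are regarded as linear maps, as in~\eqref{cycle}. Indeed, both sides are linear in $\tau$, and for $\tau=y\otimes y'$ both are equal to $e(fy\otimes gy')$. In the notation~\eqref{ab} we obtain~\eqref{trace}.
\end{proof}

\begin{remark}\label{rem-lower}
If $\Ddim X<n$, we could take $F_n=G_n=0$. Then all $b_\nu$ would vanish, contradicting~\eqref{trace}. So the hypothesis of Proposition~\ref{prop-trace} is equivalent to $\Ddim X=n$.
\end{remark}

\section{Pluri-anticanonical sections}\label{s-sections}

In this section we assume that $\Ddim X=n$, and we fix $\CE$ as in Proposition~\ref{prop-trace}. Put
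$$
A=\End(\CE),\qquad B=\Hom(\CE,\CE\otimes\omega^{-1}).
$$
Then $A$ is a finite-dimensional $\CC$-algebra which contains the projectors onto the summands $\CE_\lambda$, and $B$ is a finite-dimensional $A$-bimodule.

The sheaf $\CE$ is locally free outside a subset of codimension at least two. Hence the trace of an element of $A$ is a regular function on $X$, that is, a constant. Similarly, the trace of a product of $j$ elements of $B$ is a global section of $\omega^{-j}$. Fix a basis $\beta_1,\dots,\beta_q$ of $B$. For a word $w$ of length $|w|$ in the $\beta_i$ we write
$$
s_w=\tr(w)\in H^0(X,\omega^{-|w|}).
$$

\subsection{Orders of vanishing}

\begin{proposition}\label{prop-klt}
There is $m\ge1$ such that for every divisor $E$ over $X$ some $s\in H^0(X,\omega^{-m})$ satisfies $\ord_E(s)<m(k_E+1)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{th-procesi} there is an integer $\ell$ such that each $s_w$ is a $\CC$-linear combination of products $s_{w_1}\cdots s_{w_r}$ with $|w_i|\le\ell$ and $\sum|w_i|=|w|$. We show that $m=\ell!$ has the required property.

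Suppose that it fails for a divisor $E\subset Y$. Applying this to the sections $s_w^{m/|w|}$, we find that
\begin{equation}\label{too-high}
\ord_E(s_w)\ge|w|\,(k_E+1)
\end{equation}
for $1\le|w|\le\ell$. By the choice of $\ell$, the inequality then holds for all $w$.

Let $R\subset\KK$ be the local ring of $Y$ at the generic point of $E$, and let $\pi$ be a uniformizer of $R$. Choose a basis $\partial_1,\dots,\partial_n$ of the stalk of $T_Y$ at this point, and put $\theta=\partial_1\wedge\dots\wedge\partial_n$. Note that $\partial_i(R)\subset R$. By~\eqref{valuation} and~\eqref{too-high}, every word in the operators
$$
\beta_1/(\pi\theta),\ \dots,\ \beta_q/(\pi\theta)\in\End_\KK(\CE_\eta)
$$
has trace in $R$. By Lemma~\ref{lem-lattice} these operators preserve an $R$-lattice $\Lambda'\subset\CE_\eta$. Put $\Lambda=A\Lambda'$. This is again a lattice, because $A$ is finite-dimensional over $\CC$. Since $BA\subset B$, it satisfies
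$$
A\Lambda\subset\Lambda,\qquad (b/\theta)\Lambda\subset\pi\Lambda\quad\text{for all } b\in B.
$$

The lattice $\Lambda$ is preserved by the projectors onto the $\CE_\lambda$. So it has an $R$-basis which is a frame of $\CE$ over $\KK$. In this frame the matrices $a_{\nu,i}$, and hence also the matrices $\partial_ia_{\nu,i}$, have entries in $R$. The matrices $b_\nu/\theta$ have entries in $\pi R$. Dividing~\eqref{trace} by $\theta$, we get $1\in\pi R$, a contradiction.
\end{proof}

\subsection{Bigness}

\begin{proposition}\label{prop-big}
The divisor $-K_X$ is big.
\end{proposition}

\begin{proof}
Let $\LL$ be an algebraic closure of $\KK$. Consider the subfield of $\KK$ generated over $\CC$ by the ratios of sections of $\omega^{-j}$, for all $j\ge1$, and let $\LL_0$ be its algebraic closure in $\LL$. Suppose that $-K_X$ is not big. Then $\LL_0$ has transcendence degree less than $n$ over $\CC$. So there is a nonzero derivation $\partial_1$ of $\LL$ which vanishes on $\LL_0$. Complete it to a basis $\partial_1,\dots,\partial_n$ of $\Der(\LL)$.

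By Proposition~\ref{prop-klt} there is a nonzero section $s_0$ of $\omega^{-m}$ for some $m\ge1$. Choose $\theta_0\in\omega_\eta^{-1}\otimes\LL$ with $\theta_0^m=s_0$. For every $s\in H^0(X,\omega^{-j})$ we have $(s/\theta_0^j)^m=s^m/s_0^j$, and therefore $s/\theta_0^j\in\LL_0$.

On the space $V=\CE_\eta\otimes\LL$ consider the operators $a$ and $b/\theta_0$, where $a\in A$ and $b\in B$. They span a finite-dimensional vector space over $\CC$. A word in these operators is either an element of $A$, or a product of $j\ge1$ elements of $B$ divided by $\theta_0^j$. In both cases its trace lies in $\LL_0$. Choose a composition series
$$
0=V_0\subset V_1\subset\dots\subset V_r=V
$$
with respect to these operators. By Lemma~\ref{lem-form} each $V_j/V_{j-1}$ has an $\LL_0$-form preserved by all of them.

The projectors onto the $\CE_\lambda$ belong to $A$, so they preserve the subspaces $V_j$ and these $\LL_0$-forms. In each form choose a basis consisting of vectors from the images of the projectors. Lift each of these vectors to a vector of $V_j$ in the image of the same projector. The result is a frame of $\CE$ over $\LL$. In this frame all $a_{\nu,i}$ and $b_\nu/\theta_0$ are block upper triangular, and their diagonal blocks have entries in $\LL_0$.

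It follows that the matrices $\partial_ia_{\nu,i}$ are block upper triangular, and that the diagonal blocks of $\partial_1a_{\nu,1}$ are zero. So every term on the left side of~\eqref{trace} vanishes. The right side is nonzero, which is a contradiction.
\end{proof}

\section{Exceptional collections}\label{s-collections}

\subsection{Blocks and tilting complexes}

The following bounds are standard, see~\cite{BF,EL}. We include the arguments.

\begin{lemma}\label{lem-blocks}
If $\D(X)$ has a full exceptional collection with $d+1$ blocks, then $\Ddim X\le d$.
\end{lemma}

\begin{proof}
Denote the blocks, from left to right, by $\mathsf B_d,\dots,\mathsf B_0$. For $E\in\D(X)$ let
$$
h_E(N)=p_{1*}(N\otimes p_2^*E^\vee),\qquad N\in\D(X\times X).
$$
The functor $h_E$ is right adjoint to $F\mapsto F\boxtimes E$, and $h_E(F\boxtimes E')=F\otimes\Ext^\bullet(E,E')$. Put $N_0=\CO_\Delta$, and define $N_{i+1}$ as the cone of the sum of the counits
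$$
C_i=\bigoplus_{E\in\mathsf B_i}h_E(N_i)\boxtimes E\longrightarrow N_i.
$$
For $E\in\mathsf B_i$ the functor $h_E$ takes this morphism to an isomorphism. For $E\in\mathsf B_j$ with $j<i$ we have $h_E(C_i)=0$. By induction, $h_E(N_{i+1})=0$ for all $E\in\mathsf B_0\cup\dots\cup\mathsf B_i$.

The collection is full, so $\Hom(F\boxtimes G,N_{d+1})=0$ for all $F,G\in\D(X)$. The powers of an ample line bundle $\CO(1)\boxtimes\CO(1)$ and their shifts are box products, hence $N_{d+1}=0$. It remains to apply Lemma~\ref{lem-summands}.
\end{proof}

\begin{lemma}\label{lem-tilting}
If $T\in\D(X)$ is a tilting complex and $S=\End(T)$ has global dimension $d$, then $\Ddim X\le d$.
\end{lemma}

\begin{proof}
The tilting complex $T^\vee\boxtimes T$ identifies $\D(X\times X)$ with the category of perfect complexes of $S$-bimodules. It corresponds to the free bimodule, and $\CO_\Delta$ corresponds to $S$. The projective dimension of a finite-dimensional $\CC$-algebra as a bimodule equals its global dimension. So $S$ has a projective resolution with $d+1$ terms. The stupid truncations of this resolution give triangles to which Lemma~\ref{lem-summands} applies.
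\end{proof}

\subsection{Proofs}\label{ss-proofs}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Propositions~\ref{prop-klt} and~\ref{prop-big} verify the two hypotheses of Lemma~\ref{lem-fano}, so $X$ is of Fano type. A smooth variety of Fano type is rationally connected by~\cite{Zh}, and is a Mori dream space by~\cite[Cor.~1.3.2]{BCHM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-blocks}]
By Lemmas~\ref{lem-blocks} and~\ref{lem-tilting} and Remark~\ref{rem-lower}, in both cases $\Ddim X=n$. So Theorem~\ref{th-main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-minifold}]
Regard each member of the collection as a block. By Corollary~\ref{cor-blocks}, $X$ is of Fano type, so $-K_X$ is big.

The Chern character maps $K_0(X)\otimes\QQ\cong\QQ^{n+1}$ onto the span of the algebraic classes in $\bigoplus_{i=0}^nH^{2i}(X,\QQ)$. Each of the $n+1$ summands contains a nonzero power of a hyperplane class. Hence the algebraic classes in each summand form a line, and in particular $X$ has Picard number one. On such a variety every big divisor is ample.
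\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-minifold}]
By Theorem~\ref{th-minifold} all minifolds are Fano. Part $(i)$ follows because $\PP^4$ is the only Fano minifold of dimension $4$, see~\cite[Thm.~1.1]{GKMS}. Part $(ii)$ follows because smooth Fano varieties of a given dimension form finitely many deformation types~\cite{KMM}.

By the additivity of Hochschild homology and the Hochschild--Kostant--Rosenberg theorem, the length of a full exceptional collection equals the sum of the Betti numbers. So a variety as in $(iii)$ with a full exceptional collection would be a minifold which is not Fano.
\end{proof}

\section{Appendix. Two lemmas on traces}\label{s-appendix}

All fields in this Appendix have characteristic zero. We use the following theorem.

\begin{theorem}[Procesi~\cite{Pro}]\label{th-procesi}
The algebra of polynomial functions of $q$ square matrices of a fixed size which are invariant under simultaneous conjugation is generated by the traces of finitely many words in these matrices.
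\end{theorem}

The first lemma is a version of a classical argument, see~\cite{Bass}. A {\sf lattice} in a vector space over the fraction field of a discrete valuation ring $R$ is a finitely generated $R$-submodule which spans the space.

\begin{lemma}\label{lem-lattice}
Let $R$ be a discrete valuation ring with fraction field $\KK$, and let $c_1,\dots,c_q$ be operators on a finite-dimensional $\KK$-vector space $V$. If the traces of all words in the $c_i$ lie in $R$, then the $c_i$ preserve a lattice in $V$.
\end{lemma}

\begin{proof}
Let $S\subset\End(V)$ be the $\KK$-span of all words, including the empty one, and let $S_R$ be their $R$-span. Let $I\subset S$ be the kernel of the bilinear form $(y,y')\mapsto\tr(yy')$ on $S$. It is a two-sided ideal. All positive powers of an element of $I$ have trace zero, so $I$ consists of nilpotent elements. Hence $I$ annihilates every simple $S$-module.

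Choose words $w_1,\dots,w_r$ whose images form a basis of $S/I$. The map $y\mapsto(\tr(yw_i))_i$ embeds the image of $S_R$ in $S/I$ into $R^r$. So this image is finitely generated over $R$. Applying it to any lattice in a simple $S$-module, we obtain a lattice preserved by the $c_i$.

We now argue by induction on the length of an $S$-module $V$. Let $V'$ be a nonzero proper submodule, and let $\Lambda'\subset V'$ and $\Lambda''\subset V/V'$ be invariant lattices. Choose a linear section $j\colon V/V'\to V$. The finitely many maps $c_ij-jc_i$ send $\Lambda''$ into $\pi^{-N}\Lambda'$ for $N\gg0$, where $\pi$ is a uniformizer. Then $\pi^{-N}\Lambda'+j(\Lambda'')$ is an invariant lattice in $V$.
\end{proof}

\begin{lemma}\label{lem-form}
Let $\LL_0\subset\LL$ be algebraically closed fields, and let $c_1,\dots,c_q$ be operators on a finite-dimensional $\LL$-vector space $V$. If the traces of all words in the $c_i$ lie in $\LL_0$, then every composition factor of $V$ has an $\LL_0$-form preserved by the $c_i$.
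\end{lemma}

\begin{proof}
We regard $V$ as a module over the free algebra on $q$ generators. Let $Q$ be the spectrum of the algebra of invariants of $q$ matrices of size $\dim V$. By Theorem~\ref{th-procesi} the point of $Q(\LL)$ defined by $V$ belongs to $Q(\LL_0)$. The quotient morphism from the space of tuples of matrices to $Q$ is surjective. So there is a module $V'$ over $\LL_0$ on which all words have the same traces as on $V$.

In characteristic zero the traces determine the composition factors. Hence $V$ and $V'\otimes_{\LL_0}\LL$ have the same composition factors. By Burnside's theorem a finite-dimensional simple module over $\LL_0$ remains simple over $\LL$. So every composition factor of $V$ is obtained from a composition factor of $V'$ by extension of scalars.
\end{proof}

\end{document}
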